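\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Hmn}{H_{m/n}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\KR}{\mathrm{KR}}
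\newcommand{\HH}{\mathrm{HH}}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Com}{\mathrm{Com}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\title{Knot Floer homology, $\fsl_N$ homology and the rational DAHA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gorsky, Oblomkov, Rasmussen and Shende built from the representation $L_{m/n}$ of the rational DAHA a triply graded space with differentials $d_N$, $N\in\ZZ$. We prove that $d_0+ud_1+vd_{-1}$ computes the full knot Floer complex of the $(m,n)$ torus knot, and that $d_N$ computes its reduced $\fsl_N$ homology for every $N>0$. It follows that the whole Dunfield--Gukov--Rasmussen conjecture on differentials holds for torus knots.
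\end{abstract}

\maketitle

\section{Introduction}

Let $\cH_K$ be the reduced triply graded Khovanov--Rozansky homology of a knot $K$ \cite{KR2}. Its Euler characteristic, the HOMFLY polynomial, becomes the $\fsl_N$ polynomial at $a=q^N$ and the Alexander polynomial at $a=1$. These two are categorified by the reduced $\fsl_N$ homology $\cH_{N,K}$ \cite{KR1} and by knot Floer homology. Dunfield, Gukov and Rasmussen predicted that each specialization is carried out by a single differential.

\begin{conjecture}[\cite{DGR}]\label{conj}
There are anticommuting differentials $d_N$, $N\in\ZZ$, on $\cH_K$, of $(a,q,t)$-degree $(-2,2N,-1)$ for $N>0$, $(-2,0,-3)$ for $N=0$ and $(-2,2N,2N-1)$ for $N<0$, and an involution exchanging $d_N$ with $d_{-N}$, such that
\[
\rH(\cH_K,d_0)\cong\widehat{HFK}(K),\qquad \rH(\cH_K,d_N)\cong\cH_{N,K}\quad(N>0).
\]
\end{conjecture}

Fix coprime $m,n\ge2$. Gorsky, Oblomkov, Rasmussen and Shende \cite{GORS} proposed a model of this structure for the torus knot $T(m,n)$. Let $\hh$ be the reflection representation of $S_n$, let $L_{m/n}$ be the finite dimensional simple module of the rational Cherednik algebra, and put
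\[
\Hmn=\Hom_{S_n}(\Lambda^*\hh,\gr L_{m/n}),
\]
where $\gr$ refers to their algebraic filtration. They proved that the Euler characteristic of $\Hmn$ is the HOMFLY polynomial of $T(m,n)$. They also constructed the $d_N$, as contractions with $x_i^N$, $x_iy_i$ and $y_i^{-N}$, and computed the homology of $d_1$. Their conjecture $\Hmn\cong\cH_{T(m,n)}$ was proved by Ma \cite{Ma2}, using Mellit's computation of the right hand side \cite{Me}. That proof compares Poincar\'e polynomials, so it does not determine the homology of the differentials.

Here we determine it for all $N$. For $N=0$ we obtain more than Conjecture \ref{conj} asks for. Let $CFK(K)$ be the full knot Floer complex over $\CC[u,v]$, where $u$ and $v$ have (Alexander, Maslov) degrees $(-1,-2)$ and $(1,0)$.

\begin{theorem}\label{thm:floer}
There is a bigraded homotopy equivalence of complexes of $\CC[u,v]$-modules
\[
\bigl(\Hmn[u,v],\ d_0+u\,d_1+v\,d_{-1}\bigr)\simeq CFK(T(m,n)).
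\]
In particular $\rH(\Hmn,d_0)\cong\widehat{HFK}(T(m,n))$, and this homology lies in the two lowest $a$-degrees.
\end{theorem}

Thus $L_{m/n}$ determines every version of the knot Floer homology of $T(m,n)$. The positive differentials behave as conjectured in \cite{GORS}.

\begin{theorem}\label{thm:slN}
For every $N>0$ there is a bigraded isomorphism $\rH(\Hmn,d_N)\cong\cH_{N,T(m,n)}$.
\end{theorem}

Combined with Ma's theorem and the formal properties recalled in Section \ref{sec:daha}, these results give:

\begin{corollary}
Conjecture \ref{conj} holds, with complex coefficients, for all torus knots $T(m,n)$.
\end{corollary}

For general knots there are spectral sequences in place of single differentials. They are due to Rasmussen for $N>0$ \cite{Ra} and to Beliakova, Putyra, Robert and Wagner for $N=0$ \cite{BPRW}. The first differential of Rasmussen's spectral sequence was computed for $T(n,\infty)$ by Ballinger, Gorsky, Hogancamp and Wang \cite{BGHW}, and for $T(n,n+1)$ by Gorsky and Mellit \cite{GM}. A version of HOMFLY homology over a polynomial ring in two variables is studied by Popovi\'c \cite{Po}.

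The two theorems have independent proofs. For Theorem \ref{thm:floer} (Section \ref{sec:floer}) we write the complex as a Koszul complex on a Hilbert scheme, as the picture of \cite{GNR} suggests. The passage to the Hilbert scheme is Ma's \cite{Ma2}. We go through it because we need it to respect the differentials. The new observation is that the relevant zero locus, which consists of punctual subschemes of the curves $xy=\mathrm{const}$, has the expected dimension. This forces the complex to resolve a monomial ideal in $\CC[u,v]$, and the Alexander polynomial determines the ideal.

For Theorem \ref{thm:slN} (Sections \ref{sec:soergel}--\ref{sec:formal}) we compute all the $\fsl_N$ homologies from one complex of $\CC[\hh]\rtimes S_n$-modules, of the kind introduced by Trinh \cite{Tr}. Its dual is related to the cochains on a space of Stokes data. Trinh predicted that this space retracts onto an affine Springer fibre. Using \cite{BBMY}, we compare their rational homotopy types. Purity of the affine Springer fibre then implies that our complex is formal, which excludes higher differentials. The argument also covers unreduced homology with any potential (Corollary \ref{cor:potential}). We do not treat links or integer coefficients.

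\medskip
\noindent{\bf Grading conventions.}
All homology has complex coefficients. Put $\delta=(m-1)(n-1)/2$. Besides the exterior degree $i$, the space $\Hmn$ has the internal degree $k$ of $L_{m/n}$ and the filtration degree, which we write as $k+2r$. The dictionary of \cite{GORS} becomes
\[
a=2\delta+2i,\qquad q=2k,\qquad t=2\delta+i-2r .
\]
In Theorem \ref{thm:floer} the Alexander grading is $q/2=k$ and the Maslov grading is $t-a=-i-2r$. In Theorem \ref{thm:slN} the quantum grading is $q+Na$, and $t$ is the negative of the homological grading of \cite{Ra}.

\section{The rational Cherednik algebra}\label{sec:daha}

In this section we put the filtration and the differentials of \cite{GORS} in the form in which we use them.

\subsection{The representation}
Let $W=S_n$. We view $\hh$ as the sum zero subspace of $\CC^n$ and identify it with its dual. Put $R=\CC[x_1,\dots,x_n]$, $\bar x=\frac1n\sum x_i$ and $R_0=R/(\bar x)$. We also regard $R_0$ as the subring generated by the $x_i-x_j$, so that $R=R_0[\bar x]$.

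The Cherednik algebra is generated by $W$ and elements $x_i,y_i$ with $\sum x_i=\sum y_i=0$. By \cite{BEG}, $L=L_{m/n}$ is a graded complete intersection quotient of $R_0$, and
\begin{equation}\label{eq:char}
\sum_j z^j\tr(\sigma;L_j)=\frac{\det_\hh(1-z^m\sigma)}{\det_\hh(1-z\sigma)},\qquad\sigma\in W,
\end{equation}
where $L_j$ is the part of polynomial degree $j$. The socle $L_{2\delta}$ is a trivial representation. The part of internal degree $k$ is $L(k)=L_{\delta+k}$. The group $\mathrm{SL}_2$ acts on $L$ and contains the Fourier transform $\Phi:L(k)\to L(-k)$, which conjugates $x_i$ to $y_i$ and $y_i$ to $-x_i$.

\subsection{The filtration}
Let $\fa\subset R_0$ be the ideal generated by the invariants of positive degree, and set
\[
S_rL=\{f\in L:\ \fa^{r+1}f=0\}.
\]

\begin{lemma}[cf.\ \cite{Ma1}]
The algebraic filtration is given by $\cF^{alg}_jL(k)=S_{\lfloor(j-k)/2\rfloor}L(k)$.
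\end{lemma}

\begin{proof}
By definition \cite[\S4.2]{GORS}, $\cF_j^{alg}L(k)$ is the orthogonal complement of $\fa^eL$ in $L(k)$ for the Dunkl form, where $e=\lfloor(j+k)/2\rfloor+1$. The form is nondegenerate and $y_i$ is adjoint to $x_i$, so this is the subspace killed by $\Phi(\fa)^e$. The filtration is $\mathrm{SL}_2$-stable \cite[\S4.2]{GORS}. Apply $\Phi$ and replace $k$ by $-k$.
\end{proof}

So $\gr L=\bigoplus_{k,r}\gr_r^SL(k)$. The $x_i$ and $y_i$ act on it by commuting operators of $(k,r)$-degrees $(1,0)$ and $(-1,1)$. For the Gorenstein pairing on $L$ we have $S_rL=(\fa^{r+1}L)^\perp$. Hence there is an isomorphism of $R_0\rtimes W$-modules
\begin{equation}\label{eq:dual}
\gr L\cong(\gr_\fa L)^*,\qquad \gr_\fa L=\bigoplus_r\fa^rL/\fa^{r+1}L,
\end{equation}
under which $\gr_r^SL(k)$ is dual to the part of $\fa^rL/\fa^{r+1}L$ of polynomial degree $\delta-k$.

\subsection{The differentials}
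Let $M$ be a representation of $W$ with commuting operators $f_1,\dots,f_n$ permuted by $W$. Write $\Kos(f_i;M)=\Lambda^*\CC^n\otimes M$ for the Koszul complex and $\Kos_0(f_i;M)$ for its subcomplex $\Lambda^*\hh\otimes M$. For a new variable $s$, the operator $\sum f_i-ns$ is injective on $M[s]$ with cokernel $M$. So there is a $W$-equivariant quasi-isomorphism
\begin{equation}\label{eq:elim}
\Kos_0(f_i;M)\simeq\Kos(f_i-s;M[s]).
\end{equation}

The complex $(\Hmn,d_N)$ of \cite[\S7.1]{GORS} is $\Kos_0(f_i;\gr L)^W$, where $f_i$ is $x_i^N$, $x_iy_i$ or $y_i^{-N}$ according as $N$ is positive, zero or negative. These differentials anticommute and have the degrees listed in Conjecture \ref{conj}. Since $\Phi$ sends $(k,r)$ to $(-k,r+k)$ and $\Phi^2=(-1)^k$, the operator $\Phi\circ(-1)^r$ is an involution. It exchanges $x_i$ with $y_i$, and hence $d_N$ with $d_{-N}$.

\section{Knot Floer homology}\label{sec:floer}

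In this section we prove Theorem \ref{thm:floer}. The complex appearing in it is
\[
\mathsf K=\Kos_0\bigl((x_i+v)(y_i+u);\ \gr L[u,v]\bigr)^W .
\]
Sections \ref{ss:cusp}--\ref{ss:hilb} follow the approach of \cite{Ma2}.

\subsection{The cuspidal $D$-module}\label{ss:cusp}
Let $V=\CC^m$ and $\fg=\fsl_m$. The regular nilpotent orbit carries a unique $\mathrm{SL}_m$-equivariant local system of rank one on which a central element $z$ acts by $z^n$. Let $\cM$ be its minimal extension to $\fg$, viewed as a $D$-module. We extend the action to $\GL_m$ by letting every scalar $z$ act by $z^n$. Write points of $T^*\fg$ as pairs of matrices $(X,Y)$. We use three known facts.

\begin{enumerate}
\item[(i)] $L\cong(\cM\otimes(V^*)^{\otimes n})^{\GL_m}$. Here $W$ permutes the factors. Up to nonzero constants, $x_i$ and $y_i$ act through the $i$th factor by the matrix of coordinates and the matrix of partial derivatives on $\fg$ (\cite{CEE}; see \cite[\S2]{Ma2}).
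\item[(ii)] The characteristic variety of $\cM$ is the variety $\Com$ of commuting pairs of nilpotent matrices \cite[\S2]{Ma2}. It is irreducible of dimension $m^2-1$ \cite{Ba}.
\item[(iii)] For the Hodge filtration $F$, the module $M=\gr^F\cM$ is Cohen--Macaulay \cite[5.1.13]{Sa1}. Saito's theory applies because the monodromy is finite.
\end{enumerate}

We index $F$ so that $F_{-1}=0\ne F_0$, and absorb the constants in (i) into $X$ and $Y$. Over the regular locus $\fg^{reg}$, the module $M$ is a line bundle on the conormal bundle of the orbit. By (ii) and (iii), $M$ embeds in its restriction to $\fg^{reg}$. In particular it is a module over the reduced ring $\CC[\Com]$.

\begin{lemma}\label{lem:cee}
We have $\gr L\cong(M\otimes(V^*)^{\otimes n})^{\GL_m}$, with $x_i$ and $y_i$ acting by the transposes of $X$ and $Y$ on the $i$th factor.
\end{lemma}

\begin{proof}
Let $J$ be the ideal generated by the functions $\tr X^j$, $j\ge2$. On $\fg^{reg}$ it is the ideal of the regular nilpotent orbit, so there $F_r\cM$ is the subsheaf killed by $J^{r+1}$. The same holds on $\fg$, because $M$ embeds in its restriction to $\fg^{reg}$.

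The traceless part of $X^j$ commutes with $X$, so the corresponding adjoint vector field on $\fg$ is zero. It follows that on invariants $\sum_ix_i^j$ acts as $\frac nm\tr X^j$. Thus $F_r$ induces $S_r$ on $L$.
\end{proof}

\subsection{Weights}
For $0\le j<m$ let $\lambda_j(z)=\mathrm{diag}(1,\dots,1,z,\dots,z)$, with $j$ entries equal to $1$. Call a finite dimensional representation of $\GL_m$ \emph{admissible} if, for each $j$, all its $\lambda_j$-weights are greater than $-j(m-j)$.

\begin{lemma}\label{lem:weights}
In the $\GL_m$-equivariant derived category of $\fg\times\fg$, the module $M$ lies in the triangulated subcategory generated by the sheaves $E\otimes\cO$ with $E$ admissible.
\end{lemma}

\begin{proof}
Let $\fn\subset\mathfrak b$ be the strictly upper triangular and the upper triangular matrices. Let $\alpha_i$ be the simple roots, $\rho$ the half sum of the positive roots, and $\cB$ the flag variety. We first record only weights of $\fsl_m$.

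On the regular part of $\fn$ our connection is generated by $\sigma=\prod_iX_{i,i+1}^{-e_i}$, where $e_i\equiv-in/m \bmod\ZZ$. By coprimality we may take $0<e_i<1$. The monodromy around each divisor $X_{i,i+1}=0$ is nontrivial, so the extension to $\fn$ is clean. Its Hodge filtration is obtained by applying the order filtration to $\sigma$ \cite[\S3.b]{Sa2}.

Let $\cL_0$ be the direct image of this extension in $\fg$. Then $\gr\cL_0$ is the structure sheaf of the complete intersection
\[
X\in\fn,\qquad Y\perp[\fn,\fn],\qquad X_{i,i+1}Y_{i+1,i}=0\quad(1\le i<m),
\]
twisted by the character $\sum e_i\alpha_i-2\rho$. The term $-2\rho$ is the weight of $\det(\fg/\fn)$. The three sets of equations have the weights of $\mathfrak b$, the weights of $[\fn,\fn]$, and weight zero. The last ones are invariant under the Borel subgroup modulo the linear ones.

Let $\cL$ be the equivariant Hodge module on $\cB\times\fg$ with fibre $\cL_0$. It is a clean extension from a copy of the regular orbit, so its direct image in $\fg$ is $\cM$. By strictness of the direct image \cite{Sa1}, $M$ is, up to a shift, the hypercohomology over $\cB$ of a complex with terms $\Omega_\cB^p\otimes\gr\cL$. The fibre of $\Omega^p_\cB$ is $\Lambda^p\fn$. Using Koszul resolutions, we see that $M$ is built by shifts and cones from the objects $R\Gamma(\cB,\cO_\chi)\otimes\cO_{\fg\times\fg}$, where the line bundle $\cO_\chi$ has fibre of weight
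\[
\chi\in-2\rho+\sum_{\alpha>0}[0,3]\,\alpha .
\]
Equivalently, $\chi-\rho$ lies in $\Pi=\sum_{\alpha>0}[-\frac32,\frac32]\,\alpha$, which is stable under the Weyl group.

By Bott's theorem, $R\Gamma(\cB,\cO_\chi)$ is zero or a shifted irreducible representation whose lowest weight lies in $\rho+\Pi$. The dominant conjugate of $\lambda_j$ pairs to $1$ with $j(m-j)$ positive roots and to $0$ with the others. Restoring the central character, we find that all $\lambda_j$-weights are at least
\[
\bigl(\tfrac12-\tfrac32\bigr)j(m-j)+\tfrac nm(m-j)>-j(m-j).\qedhere
\]
\end{proof}

\subsection{From commuting matrices to the Hilbert scheme}\label{ss:hilb}
Let $\fX=\fg\times\fg\times V$. Let $\fX_j$ be the set of triples $(X,Y,w)$ for which $w$ generates, under $X$ and $Y$, a subspace of dimension $j$. The group $\GL_m$ acts freely on the open set $\fX_m$. The quotient of $\fX_m\cap(\Com\times V)$ is the reduced punctual Hilbert scheme $\Hilb_0$ of length $m$ subschemes of $\CC^2$ supported at the origin.

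The space $V$ descends to the tautological bundle $\cT$, and $w$ to its section $1$. The module $M\otimes\CC[V]$ descends to a Cohen--Macaulay sheaf $\cF$ of dimension $m-1$ with support $\Hilb_0$.

\begin{proposition}[cf.\ {\cite{Ma2}}]\label{prop:hilb}
For every $i$, restriction to $\fX_m$ gives a quasi-isomorphism
\[
(M\otimes\Sym^{n-i}V^*\otimes\Lambda^iV^*)^{\GL_m}\longrightarrow R\Gamma(\Hilb_0,\cF\otimes\Lambda^i\cT^*).
\]
\end{proposition}

\begin{proof}
We use the argument of \cite{Te,HL}. The left side is the space of invariants in $M\otimes\CC[V]\otimes\Lambda^iV^*$. By Lemma \ref{lem:weights}, it suffices to show that for $E$ admissible and $j<m$, the local cohomology of $E\otimes\Lambda^iV^*\otimes\cO_\fX$ along $\fX_j$ has no invariants.

Let $P$ be the stabilizer of $V_j=\CC^j$. Then $\fX_j=\GL_m\times^P\fX_j'$, where $\fX_j'$ is the locus on which $w$ generates $V_j$. This is a smooth subvariety. On $\fX'_j$ its normal bundle $\nu$ is the cokernel of the fibrewise injective map
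\[
\Hom(V_j,V/V_j)\to\Hom(V_j,V/V_j)^{\oplus2}\oplus V/V_j,\qquad\gamma\mapsto([\gamma,X],[\gamma,Y],\gamma w).
\]
So $\nu$ has rank $(j+1)(m-j)$ and is generated by sections of $\lambda_j$-weight $1$.

The local cohomology sheaf has a filtration with quotients $E\otimes\Lambda^iV^*\otimes\det\nu\otimes\Sym^l\nu$. On $\fX_j'$ these are generated in weights greater than
\[
-j(m-j)-(m-j)+(j+1)(m-j)=0 .
\]
Now $\fX_j'$ is a vector bundle over its $\lambda_j$-fixed locus, with fibre coordinates of weight $1$. So the cohomology of these sheaves on $\fX_j'$ has positive weights. The dual of the nilradical of $P$ has weight $1$, so the weights stay positive after taking cohomology of the nilradical. Hence the derived $P$-invariants vanish.
\end{proof}

\subsection{The curves $xy=\mathrm{const}$}

\begin{proposition}\label{prop:exact}
The homology of $\mathsf K$ lies in exterior degree $0$ and is torsion free over $\CC[u,v]$.
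\end{proposition}

\begin{proof}
Put $\varphi=(X+v)(Y+u)-s$, and consider the two term complex $\varphi^*:V^*\to V^*$ over the ring $\CC[\Com][u,v,s]$. Its $n$th tensor power is the Koszul complex of the operators $(x_i+v)(y_i+u)-s$. The $W$-invariants form its $n$th symmetric power. This has terms $\Sym^{n-i}V^*\otimes\Lambda^iV^*$, and its differential is contraction with $\varphi w$.

By \eqref{eq:elim}, Lemma \ref{lem:cee} and Proposition \ref{prop:hilb}, we obtain a $\CC[u,v]$-linear quasi-isomorphism
\[
\mathsf K\simeq R\Gamma\bigl(\Hilb_0\times\Aff^3_{u,v,s},\ \cF\otimes\Lambda^*\cT^*\bigr).
\]
On the right is the Koszul complex of the section $(x+v)(y+u)-s$ of $\cT$, where $x,y$ are the coordinates on $\CC^2$.

Let $\Sigma$ be the zero set of this section. A point $(\xi,u,v,s)$ lies in $\Sigma$ if and only if $s=uv$ and $\xi$ is contained in the curve $xy+ux+vy=0$. If $(u,v)\ne(0,0)$, this curve is smooth at the origin, so there is exactly one such $\xi$. If $(u,v)=(0,0)$, then $\xi$ is given by an ideal of colength $m$ in $\CC[[x,y]]/(xy)$. Every such ideal is of the form $(x^b,y^c)$ or $(x^b+\kappa y^c)$, so they form a set of dimension one. Therefore $\dim\Sigma=2$, and every two dimensional component of $\Sigma$ dominates the $(u,v)$-plane.

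The pullback of $\cF$ is Cohen--Macaulay of dimension $m+2$, and $\cT$ has rank $m$. So the section is locally a regular sequence on it, and the Koszul complex resolves a Cohen--Macaulay sheaf $\cF_\Sigma$ of dimension two. The associated points of $\cF_\Sigma$ are generic points of two dimensional components of $\Sigma$. Hence $\cF_\Sigma$ is torsion free over $\CC[u,v]$.

Finally, $\mathsf K\simeq R\Gamma(\cF_\Sigma)$. The left side lives in cohomological degrees $\le0$ and the right side in degrees $\ge0$. So both are quasi-isomorphic to $\Gamma(\cF_\Sigma)$.
\end{proof}

\subsection{The staircase}
Write the symmetrized Alexander polynomial of $T(m,n)$ as
\[
\Delta(z)=z^{-\delta}\frac{(1-z^{mn})(1-z)}{(1-z^m)(1-z^n)}=\sum_{j=0}^{2l}(-1)^jz^{k_j},\qquad k_0<k_1<\dots<k_{2l}=\delta .
\]
Since $T(m,n)$ has a positive lens space surgery, $CFK(T(m,n))$ is homotopy equivalent to the following staircase complex \cite{OS}. It has free generators $g_0,\dots,g_{2l}$ of Alexander degrees $k_j$, and $g_{2l}$ has Maslov degree $0$. The differential vanishes on $g_j$ for even $j$, and
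\begin{equation}\label{eq:stair}
\partial g_j=v^{k_j-k_{j-1}}g_{j-1}-u^{k_{j+1}-k_j}g_{j+1}\qquad(j\text{ odd}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:floer}]
The character of $\sum(-1)^i\Lambda^i\hh$ equals $n$ on $n$-cycles and vanishes elsewhere. So \eqref{eq:char} gives
\begin{equation}\label{eq:alex}
\sum_{i,k}(-1)^iz^k\dim\Hom_W(\Lambda^i\hh,L(k))=\Delta(z).
\end{equation}

Grade $\mathsf K$ by $(k,r+i)$, with $v$ and $u$ in degrees $(1,0)$ and $(-1,1)$. The differential preserves this bigrading. By Proposition \ref{prop:exact}, $\mathsf K$ is a bigraded free resolution of a torsion free module, whose rank is $\Delta(1)=1$. This module embeds in its double dual, which is free of rank one. The degrees of $u$ and $v$ are linearly independent, so up to a shift the module is a monomial ideal.

Hence $\mathsf K$ is homotopy equivalent to the minimal resolution of a monomial ideal in two variables. Order the generators of the ideal by their $k$-degree. There is one relation for each consecutive pair, and its $k$-degree lies strictly between theirs. So the resolution has the form \eqref{eq:stair} for some strictly increasing sequence of exponents. No terms cancel in its Euler characteristic, so by \eqref{eq:alex} the sequence is $(k_j)$.

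The equivalence preserves $k$, $r+i$ and $i$, and therefore also the grading $-i-2r$. The only element of $\Hmn$ with $k=\delta$ is, up to scale, the socle of $L$, for which $i=r=0$. So the Maslov gradings agree. The last statement of the theorem follows by setting $u=v=0$.
\end{proof}

\section{From Soergel bimodules to the Springer sheaf}\label{sec:soergel}

We now turn to Theorem \ref{thm:slN}. In this section we express the $\fsl_N$ complexes for all $N$ through a single complex $A$.

\subsection{The Khovanov--Rozansky complex}
Let $c_1$ and $c_2$ be the products of the odd and of the even Artin generators of the braid group on $n$ strands. Then $c_1c_2$ is conjugate to $\sigma_1\cdots\sigma_{n-1}$. So $T(m,n)$ is the closure of
\[
\beta=(c_1c_2)^m=\sigma_{i_1}\cdots\sigma_{i_\ell},\qquad\ell=m(n-1).
\]
For $I\subset\{1,\dots,\ell\}$ let $\BS_I$ be the tensor product over $R$ of the bimodules $R\otimes_{R^{s_{i_j}}}R$, $j\notin I$. The multiplication maps make $\BS^j=\bigoplus_{|I|=j}\BS_I$ into the Rouquier complex of $\beta$. The left and right variables $x_i,x_i'$ have degree $2$.

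Let $\Bbbk$ be $\CC$ or a polynomial ring over $\CC$. Let $p\in\Bbbk[x]$ be monic of degree $N$, with antiderivative $P$. On $\Bbbk\otimes\BS_I\otimes\Lambda[\theta_1,\dots,\theta_n]$ put
\[
d_+=\sum_i(x_i-x_i')\frac{\partial}{\partial\theta_i},\qquad d_-=\sum_i\frac{P(x_i)-P(x_i')}{x_i-x_i'}\,\theta_i .
\]
The homology of $d_+$ is the Hochschild homology $\Bbbk\otimes\HH_*(\BS_I)$. Taking the homology of $d_++d_-$ in each term of the Rouquier complex gives the unreduced Khovanov--Rozansky complex $\KR_p$ (\cite{KR1,Ra}; see \cite[\S3]{BGHW}). The reduced $\fsl_N$ complex is $\KR_{x^N}/x_1\KR_{x^N}$, and its $j$th term has $t$-degree $\ell-j$.

\subsection{The complex $A$}
From now on $G=\GL_n$, with Borel subgroup $B=TU$, flag variety $\cB$ and unipotent variety $\cU$. Let $Z$ be the smooth variety of tuples $(g,F_0,\dots,F_\ell)\in G\times\cB^{\ell+1}$ such that $F_\ell=gF_0$ and each $F_j$ differs from $F_{j-1}$ at most in the subspace of dimension $i_j$. The divisors $F_{j-1}=F_j$ have normal crossings. Let $Z_I$ be their intersection over $j\in I$, and let $Z^\circ$ be the complement of their union. Write $f$ for the projections to $G$, and put
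\[
\cK_I=f_*\CC_{Z_I},\qquad\cK^j=\bigoplus_{|I|=j}\cK_I .
\]

We regard these as equivariant complexes of mixed Hodge modules. A mixed Hodge structure of Hodge--Tate type has a canonical splitting over $\CC$, compatible with morphisms and tensor products. We call it the weight grading.

Let $\cG$ be the direct image of the constant sheaf under $G\times^BB\to G$. The group $W$ acts on it, with $\cG^W=\CC_G$. Let $\Spr=\cG|_\cU$. We need the following standard facts; see \cite{Lu1,Lu2,Tr}. Each $\cK_I$ is a sum of shifted unipotent character sheaves, and for $\GL_n$ all of these are summands of $\cG$. Moreover
\[
\Ext_G^*(\cG,\cG)=\rH_T^*(T)\rtimes W=(R\otimes\Lambda[\theta])\rtimes W,\qquad\Ext_G^*(\Spr,\Spr)=R\rtimes W,
\]
and restriction to $\cU$ sets $\theta_i=0$. Here $x_i$ has degree $2$, $\theta_i$ has degree $1$, and both have weight $2$. If $G$ is replaced by $\PGL_n$ as the acting group, then $R$ is replaced by $R_0$.

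Put $E=R_0\rtimes W$, and identify left and right $E$-modules by $w\mapsto w^{-1}$. The restriction maps make
\[
A^j=\Hom^*_{\PGL_n}(\Spr,\cK^j|_\cU)
\]
a bounded complex of finitely generated graded projective $E$-modules. Without the statement about $d_-$, the next result is due to Webster--Williamson \cite{WW} and Trinh \cite{Tr}. The description of $d_-$ as a cup product appears in \cite{MG}.

\begin{proposition}\label{prop:HH}
There is an $R^W$-linear isomorphism of complexes
\[
\HH_*(\BS^\bullet)\cong(\Lambda[\theta]\otimes R\otimes_{R_0}A)^W
\]
under which $d_-$ becomes multiplication by $\sum p(x_i)\theta_i$.
\end{proposition}

\begin{proof}
We have $Z_I=G\times^BO_I$, where $O_I$ is the product over $B$ of the relevant minimal parabolic subgroups. So $\rH_G^*(Z_I)=\rH_T^*(O_I)$, with $T$ acting by conjugation, while $\rH^*_{T\times T}(O_I)=\BS_I$ is pure of Tate type.

The first Borel construction is a torus bundle over the second, with Chern classes $x_i-x_i'$. The second page of its Leray spectral sequence is $(\BS_I\otimes\Lambda[\theta],d_+)$, and the later differentials vanish for weight reasons. Thus $\rH_G^*(Z_I)$ is Hodge--Tate, and its weight grading identifies it with $\HH_*(\BS_I)$. This is compatible with products and pullbacks.

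In the same way $\rH_T^*(G)=\HH_*(R\otimes_{R^W}R)$. The formula for $d_-$ defines a class $\tau$ in this ring, and $d_-$ is multiplication by $f^*\tau$. The restriction $\rH_T^*(G)\to\rH_T^*(T)$ is injective, since $G$ is equivariantly formal, and it takes $\tau$ to $\sum p(x_i)\theta_i$. So $\tau$ is $W$-invariant, that is, $\tau\in\rH_G^*(G)$.

By the decomposition theorem, $\cK_I$ is a sum of shifted simple summands of $\cG$ tensored with constant Hodge structures, and it is pure of weight $0$. These Hodge structures are of Tate type, because $\rH_G^*(Z_I)$ is Hodge--Tate and each summand of $\cG$ has nonzero equivariant cohomology.

Let $Q_I\subset\Hom_G^*(\cG,\cK_I)$ be the part whose weight equals its degree. The natural maps
\[
Q_I\otimes\Lambda[\theta]\to\Hom_G^*(\cG,\cK_I),\qquad Q_I\to\Hom_G^*(\Spr,\cK_I|_\cU)\leftarrow R\otimes_{R_0}\Hom^*_{\PGL_n}(\Spr,\cK_I|_\cU)
\]
are isomorphisms, since they are so with $\cG$ in place of $\cK_I$. Finally $\rH_G^*(Z_I)=\Hom_G^*(\cG,\cK_I)^W$, and $\tau$ acts through its image $\sum p(x_i)\theta_i$ in $\Ext_G^*(\cG,\cG)$.
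\end{proof}

\begin{corollary}\label{cor:KR}
Let $A'=A\otimes\sgn$. Then $\KR_p$ is quasi-isomorphic to the total complex of $\Kos(p(x_i);\Bbbk\otimes R\otimes_{R_0}A')^W$. The reduced $\fsl_N$ complex is quasi-isomorphic to the total complex of $\Kos_0(x_i^N;A')^W$.
\end{corollary}

\begin{proof}
The isomorphism $\Lambda^{n-i}[\theta]\cong\Lambda^i\CC^n\otimes\sgn$ identifies $(\Bbbk\otimes\HH_*(\BS^j),d_-)$ with the stated Koszul complex for $A'^j$. Since $A'^j$ is free over $R_0$, the homology of this complex lies in Koszul degree $0$. It is therefore naturally isomorphic to the homology of $d_++d_-$. This proves the first claim.

Now take $\Bbbk=\CC[s]$ and $p=x^N-s$. By what we have just shown, $\KR_p$ is free over $\CC[s]$, and $\KR_p/s=\KR_{x^N}$. On $\KR_p$ we have $x_1^N=s$. So $x_1$ is injective, and its cone is quasi-isomorphic to the reduced complex.

The closure of $\beta$ is a knot, so the actions of all the $x_i$ on $\KR_p$ are homotopic \cite{Ra}. We may therefore take the cone of $\bar x$ instead. By the first claim and \eqref{eq:elim}, this is the cone of $\bar x$ on $\Kos_0(x_i^N;A'[\bar x])^W$, which is quasi-isomorphic to $\Kos_0(x_i^N;A')^W$.
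\end{proof}

\section{From braids to affine Springer fibres}\label{sec:springer}

Let $\bar T\subset\bar B$ be the images of $T\subset B$ in $\PGL_n$. Let $Z_U^\circ\subset Z_\cU^\circ$ be the preimages of $U$ and $\cU$ in $Z^\circ$. In this section we show that the ring
\[
H=\rH^*_{\bar T}(Z_U^\circ)
\]
is the homology of the dual of $A$, and that it is isomorphic to $\gr_\fa L$.

\subsection{Moduli of connections}
Let $\varpi$ be the $n\times n$ matrix with ones just above the diagonal and $t$ in the lower left corner, and let $\psi=\varpi^m$. Let $\Sp$ be the affine Springer fibre of $\psi$ in the affine flag variety of $\mathrm{SL}_n$. It is projective and paved by affine spaces \cite{LS}. Give $\mathfrak l=\fsl_n((t^{-1}))$ the principal grading, in which $\varpi$ has degree $1$. Let $K_\infty$ be the pro-unipotent group whose Lie algebra is spanned by $\mathfrak l_{\le-m}$ and the $\varpi^{-j}$ with $j>0$, $n\nmid j$.

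Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY} study the moduli space $\fM_{Hod}$ of $\mathrm{SL}_n$-bundles on $\PP^1$ with a $\lambda$-connection of the following kind. At $0$ there is a simple pole, and a full flag strictly lowered by the residue. At $\infty$ there is a $K_\infty$-level structure, in which the connection lies in $\lambda d-(\psi+\mathfrak l_{\le0})\,dt/t$. Let $\fM_{dR}$ be the fibre $\lambda=1$.

Write $x_i$ for the Chern classes of the graded pieces of the flag. For $2\le j\le n$ let $P_j\in\rH^{2j-2}$ be the integral over $\PP^1$ of the $j$th Chern class of the universal bundle. We use three results.

\begin{enumerate}
\item[(A)] $\fM_{Hod}$ is an algebraic space, smooth of relative dimension $2\delta$ over the $\lambda$-line. The natural maps $\Sp\to\fM_{Hod}\leftarrow\fM_{dR}$ induce isomorphisms on cohomology \cite[\S\S2--3]{BBMY}.
\item[(B)] The ring $\rH^*(\Sp)$ is generated by the $x_i$ and the $P_j$ \cite[Theorem 1.2.1]{OY2}.
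\item[(C)] Let $\CC^*$ act on $\Sp$ by scaling $\varpi$, with equivariant parameter $\epsilon$. Filter $\rH^*_{\CC^*}(\Sp)|_{\epsilon=1}$ by polynomial degree in the $x_i$. The associated graded ring is the quotient $L$ of $R_0$ \cite[\S8]{OY1}.
\end{enumerate}

The objects classified by $\fM_{Hod}$ have slope $m/n$ at infinity, so they are irreducible, even formally. It follows that $\fM_{Hod}$ is separated. Indeed, over a discrete valuation ring, an isomorphism of generic fibres can be scaled to have nonzero reduction. The reduction is injective by irreducibility, and taking determinants shows that the scale factor is a unit.

\subsection{The Riemann--Hilbert map}
The next statement is essentially our case of the Riemann--Hilbert conjecture of \cite{BBMY}. For $\mathrm{SL}_n$ it follows from classical Stokes theory.

\begin{proposition}\label{prop:RH}
The map $Z_\cU^\circ\to\cU$ is smooth of relative dimension $\ell$, and $Z_U^\circ$ is a holomorphic principal $\bar B$-bundle over $\fM_{dR}$. Under the resulting isomorphism $H\cong\rH^*(\Sp)$, the classes $P_j$ are pulled back from $\rH^*_{\PGL_n}(Z_\cU^\circ)$.
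\end{proposition}

\begin{proof}
\emph{Points of $\fM_{dR}$.} For $j\ge0$ the space $\mathfrak l_{-j}$ is the sum of $[\psi,\mathfrak l_{-j-m}]$ and, if $n\nmid j$, the line $\CC\varpi^{-j}$. A term of a connection in this line can be removed by a gauge transformation $\exp(c\varpi^{-j})$. A term in the first summand can be removed using $\mathfrak l_{-j-m}$. By successive approximation, every connection of the allowed form is $K_\infty$-equivalent to $\nabla_0=d-\psi\,dt/t$.

The automorphisms of $\nabla_0$ are scalars. So a point of $\fM_{dR}$ is an isomorphism class of logarithmic connections on $(\Aff^1,0)$ that are formally isomorphic to $\nabla_0$ at $\infty$, with a flag strictly lowered by the residue. The determinant of such a connection is automatically trivial.

\emph{Stokes data.} By the Deligne--Malgrange theorem \cite[Ch.~IV]{Mal}, connections on $\CC^*$ that are regular at $0$ are equivalent to Stokes filtered local systems on the circle. The formal type corresponds to the associated graded local system.

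The exponential factors of $\nabla_0$ are the $n$ branches of $\frac nmt^{m/n}$. They form a regular $n$-gon, which rotates through $2\pi m/n$ as $t$ goes once around the circle. The order of their real parts changes alternately by the permutations underlying $c_1$ and $c_2$, each occurring $m$ times. So a Stokes filtered local system with these factors, each of multiplicity one, and with a basis of one stalk, is a point of $Z^\circ$.

The graded local system has rank one on a connected $n$-fold cover of the circle, so it is determined by $\det g$. It is that of $\nabla_0$ exactly when $\det g=1$.

The monodromy $g$ is unipotent if and only if there is a logarithmic extension over $0$ with nilpotent residue $\eta$, and this extension is unique. The fundamental solution $h(t)t^{-\eta}$ with $h(0)=1$ identifies the fibre at $0$ with the space of flat sections, and $g$ with $\exp(\pm2\pi i\eta)$.

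Let $\widehat\fM\to\fM_{dR}$ be the $\bar B$-bundle of projective frames at $0$ adapted to the flag. We have obtained an equivariant bijection $\widehat\fM\to Z_U^\circ$. We have also shown that the stabilizer in $G$ of any point of $Z^\circ_\cU$ consists of scalars.

\emph{Smoothness.} Suppose $f:Z^\circ\to G$ is not a submersion at $(g,F_\bullet)\in Z_\cU^\circ$. Then the map sending a chain of flags to $(F_0,F_\ell)$ is not transverse to the graph of $g$. Identify $T^*_{F_j}\cB$ with the nilradical $\fn_j$ of the stabilizer of $F_j$. The conormal space to the $G$-orbit of $(F_{j-1},F_j)$ consists of the pairs $(\xi,-\xi)$ with $\xi\in\fn_{j-1}\cap\fn_j$. So there is a nonzero $\xi$ that lies in every $\fn_j$ and commutes with $g$. Then $1+\xi$ is a nonscalar element of the stabilizer, a contradiction.

Thus $Z_U^\circ$ is smooth of dimension $\dim U+\ell=\dim\bar B+2\delta=\dim\widehat\fM$.

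\emph{Holomorphy.} After passing to $t^{1/n}$ and shearing, the leading term at $\infty$ becomes regular semisimple. By Sibuya's theorem on asymptotic solutions with parameters (see \cite{Bo}), the Stokes flags depend holomorphically on the connection. So $\widehat\fM\to Z_U^\circ$ is a holomorphic bijection between manifolds of the same dimension, hence a biholomorphism.

Finally, the universal bundle is defined on the moduli space without a flag at $0$. The projective frame bundle of that space maps bijectively to $Z_\cU^\circ$. This bijection is a homeomorphism, because forgetting the flag is a proper surjection on both sides. This proves the last statement.
\end{proof}

\subsection{The homology of the dual complex}
Let $C=\Hom_{R_0}(A,R_0)\cong\Hom_E(A,E)$. Since $\cK^j|_\cU$ is a sum of shifted summands of $\Spr$, we have
\[
C^{-j}=\Hom^*_{\PGL_n}(\cK^j|_\cU,\Spr)=\Hom^*_{\bar T}(\cK^j|_U,\CC_U).
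\]
The constant sheaves on the $Z_I$ resolve the extension by zero of $\CC_{Z^\circ}$. So $f_!\CC_{Z^\circ}$ has a finite filtration with layers $\cK^j[-j]$. By base change and smoothness,
\begin{equation}\label{eq:total}
\Hom^*_{\PGL_n}(f_!\CC_{Z^\circ}|_\cU,\Spr)=\rH^*_{\PGL_n}(Z^\circ_\cU,f^*\Spr)[2\ell](\ell)=H[2\ell](\ell).
\end{equation}

\begin{lemma}\label{lem:HC}
The ring $H$ is Hodge--Tate. Let $H^{d,w}$ be its part of degree $2d$ and weight $2w$. There is an isomorphism of $E$-modules $\rH(C)\cong H$ placing $H^{d,w}$ in homological degree $-2(w-d)$ and internal degree $2w-2\ell$. The group $W$ acts on $H$ by ring automorphisms that permute the $x_i$ and fix the $P_j$.
\end{lemma}

\begin{proof}
The filtration gives a spectral sequence of mixed Hodge structures from $C$ to \eqref{eq:total}. The part of $C^{-j}$ of internal degree $e$ is pure of Tate type and weight $e$. So the spectral sequence degenerates after the first differential, and $\rH(C)$ is $H$ with its weight grading. There is no odd cohomology, since $H\cong\rH^*(\Sp)$.

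By \eqref{eq:total}, the action of $W$ is linear over $\rH^*_{\PGL_n}(Z^\circ_\cU)$ and fixes $1$. The last statement now follows from Proposition \ref{prop:RH} and (B).
\end{proof}

Since $H$ has finite length, local duality over $R_0$ gives
\begin{equation}\label{eq:localdual}
\rH(A')\cong H^*,
\end{equation}
with $(H^{d,w})^*$ in homological degree $n-1+2(w-d)$ and internal degree $4\delta-2w$.

\begin{lemma}\label{lem:count}
\textup{(a)} $\sum_d\dim H^{d,w}=\dim L_w$ for every $w$.

\textup{(b)} $P_j$ lies in $H_{\ge j}:=\bigoplus_{d}\bigoplus_{w\ge j}H^{d,w}$.
\end{lemma}

\begin{proof}
(a) Let $T_\beta$ be the image of $\beta$ in the Hecke algebra of $G(\mathbb F_q)$. The $U(\mathbb F_q)$-invariant functions on $\cB(\mathbb F_q)$ form the regular representation of this algebra. So $|Z_U^\circ(\mathbb F_q)|$ is $q^{\dim U}$ times the trace of $T_\beta$ in the regular representation.

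By \cite[\S9]{Jo}, the trace of $T_\beta$ is $(-1)^iq^{m(n-1-i)}$ on the representation deforming $\Lambda^i\hh$, and zero on the other irreducibles. Hence
\[
|Z_U^\circ(\mathbb F_q)|=q^{\dim U}(q^m-1)^{n-1}.
\]
By \cite{Ka} and Poincar\'e duality, the weight polynomial of $\rH^*(Z_U^\circ)$ is $(1-q^m)^{n-1}$. That of $H$ is obtained by dividing by $(1-q)^{n-1}$. Compare with \eqref{eq:char}.

(b) We have $w\ge d$ throughout, because $Z^\circ_U$ is smooth. By Proposition \ref{prop:HH} and \eqref{eq:localdual}, $H^W$ is dual to the part of the reduced HOMFLY homology of $T(m,n)$ coming from $\HH_n\cong\HH^0$. By \cite{Me}, the Poincar\'e polynomial of this part is the rational $q,t$-Catalan polynomial. In particular, its homological grading counts Dyck paths in the $m\times n$ rectangle by area. So it is one dimensional in each of its two extreme homological degrees.

It follows that the part of $H^W$ with $w=d$ is spanned by $1$. The class $P_j$ is invariant and has $d=j-1>0$, so all its components have $w\ge j$.
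\end{proof}

With the perverse filtration in place of the weight grading, the invariant part of the next statement is a conjecture of \cite{OY2} proved in \cite{Ma2}. A similar count with opposite filtrations is used by Kivinen \cite{Ki}.

\begin{proposition}\label{prop:ring}
There is an isomorphism of $E$-modules $H\cong\gr_\fa L$ taking $H^{w-r,w}$ to the part of $\fa^rL/\fa^{r+1}L$ of polynomial degree $w$.
\end{proposition}

\begin{proof}
The ring $\widetilde H=\rH^*_{\CC^*}(\Sp)$ is free over $\CC[\epsilon]$, and $\widetilde H/\epsilon=H$. The classes $x_i$ and $P_j$ have natural lifts to it, and we shift the $x_i$ by a multiple of $\epsilon$ so that $\sum x_i=0$. The universal bundle is constant along $\Sp\times\{\infty\}$. So the localization formula on $\PP^1$ gives
\begin{equation}\label{eq:loc}
\epsilon P_j=\kappa\,e_j(x)+(\text{a polynomial in $x$ and $\epsilon$ of $x$-degree less than $j$}),\qquad\kappa\ne0,
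\end{equation}
where $e_j$ is the elementary symmetric function.

Give $x_i$ order $1$ and $P_j$ order $j$. Let $\widetilde D_w\subset\widetilde H$ be the $\CC[\epsilon]$-span of the monomials of order at most $w$, and let $D_w$ be its image in $H$. By \eqref{eq:loc} and (C), the rank of $\widetilde D_w$ is $\dim L_{\le w}$. By (B) and Lemma \ref{lem:count}(b), we have $H=D_w+H_{\ge w+1}$. With Lemma \ref{lem:count}(a), this gives
\[
\dim L_{\le w}=\operatorname{codim}H_{\ge w+1}\le\dim D_w\le\operatorname{rank}\widetilde D_w=\dim L_{\le w}.
\]
So both inequalities are equalities.

The first equality says that $H=D_w\oplus H_{\ge w+1}$ for all $w$. Both filtrations are multiplicative and $W$-stable. Hence $\gr^DH$ is isomorphic to $H$ with its weight grading, compatibly with $E$ and with the cohomological degree.

The second equality says that $\widetilde D_w$ is a direct summand of $\widetilde H$. So $\gr^{\widetilde D}\widetilde H$ is free over $\CC[\epsilon]$ and reduces to $\gr^DH$ at $\epsilon=0$. It embeds in its localization, which is $L[\epsilon^{\pm1}]$ by (C). By \eqref{eq:loc}, the image is the subring generated by $L$, $\epsilon$ and the $e_j(x)/\epsilon$. This is the extended Rees algebra of the ideal $\fa L$, and its reduction at $\epsilon=0$ is $\gr_\fa L$. An element of $\epsilon^{-r}L_w$ has order $w$ and cohomological degree $2(w-r)$. The isomorphism is $W$-equivariant because it is so on the generators.
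\end{proof}

\section{Formality}\label{sec:formal}

We have now identified the homology of $A'$ with $\gr L$. It remains to show that $A'$ is determined by its homology.

\begin{theorem}\label{thm:formal}
In the derived category of graded $E$-modules, $A'$ is isomorphic to $\gr L$ with zero differential. The summand $\gr_r^SL(k)$ lies in homological degree $n-1+2r$ and internal degree $2k+2\delta$.
\end{theorem}

\begin{proof}
By \eqref{eq:dual}, \eqref{eq:localdual} and Proposition \ref{prop:ring}, it suffices to show that $C$ is isomorphic to its homology.

Let $\Omega$ be the Sullivan algebra of forms on the Borel construction of $Z_U^\circ$ for $\bar T$. It is a commutative dg algebra over $R_0$. By Proposition \ref{prop:RH} and (A), it is quasi-isomorphic to the algebra of forms on $\Sp$. The latter is formal, since $\Sp$ is a projective variety with pure cohomology \cite[Theorem 3.3]{CC}. A map from the polynomial ring $R_0$ to a commutative dg algebra is determined up to homotopy by its effect on cohomology. Hence $\Omega\simeq H$ as dg $R_0$-modules.

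Now identify the $\bar T$-equivariant derived category of a point with that of dg $R_0$-modules \cite[\S12]{BL}. Apply $R\Hom_{\bar T}(-|_U,\CC_U)$ to the filtration of $f_!\CC_{Z^\circ}$. We find that $\Omega[2\ell]$ is an iterated extension of the free modules $C^{-j}[j]$. So it has a semifree model $\bigoplus C^{-j}[j]$, whose differential is that of $C$ plus terms lowering $j$ by at least two. Filtering the endomorphism complex of this model gives the first inequality in
\[
\dim\rH(R\Hom_{R_0}(\Omega,\Omega))\le\dim\rH(\End_{R_0}C)\le\dim\Ext^*_{R_0}(\rH(C),\rH(C)).
\]
The second comes from the spectral sequence $\Ext^*_{R_0}(\rH(C),\rH(C))\Rightarrow\rH(\End_{R_0}C)$.

Since $\Omega\simeq H\cong\rH(C)$, both outer terms equal the finite number $\dim\Ext_{R_0}^*(H,H)$. So the spectral sequence degenerates, and every $R_0$-linear endomorphism of $\rH(C)$ lifts to $C$.

Lift the endomorphism that acts by $j$ on $\rH^j(C)$. Averaging over $W$ and taking the component of internal degree zero, we may assume that the lift is $E$-linear and graded. Its generalized eigenspaces split $C$ into subcomplexes of $E$-modules, each with homology in at most one degree. So $C$ is isomorphic to its homology.
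\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slN}]
By Corollary \ref{cor:KR} and Theorem \ref{thm:formal}, the reduced $\fsl_N$ complex is quasi-isomorphic to
\[
\Kos_0(x_i^N;\gr L)^W=(\Hmn,d_N).
\]
An element of degree $(i,k,r)$ has homological degree $n-1+2r-i$. Its $t$-degree is therefore $\ell-(n-1+2r-i)=2\delta+i-2r$. Its quantum degree is $2k+2Ni$ up to an overall shift. The Euler characteristic of $\Hmn$ is the HOMFLY polynomial \cite{GORS}, and this fixes the shift: the quantum degree is $q+Na$.
\end{proof}

\begin{corollary}\label{cor:potential}
For every monic $p\in\Bbbk[x]$, the unreduced complex $\KR_p$ of $T(m,n)$ is quasi-isomorphic to
\[
\Kos\bigl(p(x_i);\ \Bbbk\otimes R\otimes_{R_0}\gr L\bigr)^W.
\]
Rasmussen's spectral sequence from the unreduced HOMFLY homology of $T(m,n)$ to its unreduced $\fsl_N$ homology has no differentials after the first.
\end{corollary}

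\begin{proof}
The first statement follows from Corollary \ref{cor:KR} and Theorem \ref{thm:formal}. For $p=x^N$, Proposition \ref{prop:HH} identifies the displayed complex with the first page of the spectral sequence. So the second page and the abutment have the same finite dimension.
\end{proof}

\begin{thebibliography}{BGHW}

\bibitem[BGHW]{BGHW} W. Ballinger, E. Gorsky, M. Hogancamp, J. Wang, \emph{Stable deformed $\mathfrak{gl}_N$ homology of torus knots}, arXiv:2507.00175.

\bibitem[Ba]{Ba} V. Baranovsky, \emph{The variety of pairs of commuting nilpotent matrices is irreducible}, Transform. Groups 6 (2001).

\bibitem[BPRW]{BPRW} A. Beliakova, K. Putyra, L.-H. Robert, E. Wagner, \emph{A proof of Dunfield--Gukov--Rasmussen conjecture}, arXiv:2210.00878.

\bibitem[BEG]{BEG} Y. Berest, P. Etingof, V. Ginzburg, \emph{Finite-dimensional representations of rational Cherednik algebras}, Int. Math. Res. Not. (2003).

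\bibitem[BL]{BL} J. Bernstein, V. Lunts, \emph{Equivariant sheaves and functors}, Lecture Notes in Math. 1578, Springer, 1994.

\bibitem[BBMY]{BBMY} R. Bezrukavnikov, P. Boixeda Alvarez, M. McBreen, Z. Yun, \emph{Non-abelian Hodge moduli spaces and homogeneous affine Springer fibers}, arXiv:2209.14695.

\bibitem[Bo]{Bo} P. Boalch, \emph{Symplectic manifolds and isomonodromic deformations}, Adv. Math. 163 (2001).

\bibitem[CEE]{CEE} D. Calaque, B. Enriquez, P. Etingof, \emph{Universal KZB equations: the elliptic case}, Progr. Math. 269, Birkh\"auser, 2009.

\bibitem[CC]{CC} D. Chataur, J. Cirici, \emph{Rational homotopy of complex projective varieties with normal isolated singularities}, arXiv:1503.05347.

\bibitem[DGR]{DGR} N. Dunfield, S. Gukov, J. Rasmussen, \emph{The superpolynomial for knot homologies}, Experiment. Math. 15 (2006).

\bibitem[GM]{GM} E. Gorsky, A. Mellit, \emph{Tautological classes for $(n,n+1)$ torus knots}, arXiv:2601.16877.

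\bibitem[GNR]{GNR} E. Gorsky, A. Negu\c{t}, J. Rasmussen, \emph{Flag Hilbert schemes, colored projectors and Khovanov--Rozansky homology}, Adv. Math. 378 (2021).

\bibitem[GORS]{GORS} E. Gorsky, A. Oblomkov, J. Rasmussen, V. Shende, \emph{Torus knots and the rational DAHA}, Duke Math. J. 163 (2014); arXiv:1207.4523.

\bibitem[HL]{HL} D. Halpern-Leistner, \emph{The derived category of a GIT quotient}, J. Amer. Math. Soc. 28 (2015).

\bibitem[Jo]{Jo} V. Jones, \emph{Hecke algebra representations of braid groups and link polynomials}, Ann. of Math. 126 (1987).

\bibitem[Ka]{Ka} N. Katz, appendix to T. Hausel, F. Rodriguez-Villegas, \emph{Mixed Hodge polynomials of character varieties}, Invent. Math. 174 (2008).

\bibitem[KR1]{KR1} M. Khovanov, L. Rozansky, \emph{Matrix factorizations and link homology}, Fund. Math. 199 (2008).

\bibitem[KR2]{KR2} M. Khovanov, L. Rozansky, \emph{Matrix factorizations and link homology II}, Geom. Topol. 12 (2008).

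\bibitem[Ki]{Ki} O. Kivinen, \emph{Opposite filtrations on the parabolic compactified Jacobian}, arXiv:2611.26789.

\bibitem[Lu1]{Lu1} G. Lusztig, \emph{Character sheaves I--V}, Adv. Math. (1985--1986).

\bibitem[Lu2]{Lu2} G. Lusztig, \emph{Cuspidal local systems and graded Hecke algebras II}, CMS Conf. Proc. 16 (1995).

\bibitem[LS]{LS} G. Lusztig, J. M. Smelt, \emph{Fixed point varieties on the space of lattices}, Bull. London Math. Soc. 23 (1991).

\bibitem[Ma1]{Ma1} X. Ma, \emph{Rational Cherednik algebras and knot invariants: filtrations}, arXiv:2402.18770.

\bibitem[Ma2]{Ma2} X. Ma, \emph{From Cherednik algebras to torus knot homology via cuspidal $D$-modules}, arXiv:2407.00971.

\bibitem[Mal]{Mal} B. Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Progr. Math. 96, Birkh\"auser, 1991.

\bibitem[MG]{MG} T. Mej\'ia-G\'omez, \emph{Khovanov--Rozansky homologies, Bott--Samelson spaces and twisted cohomology}, arXiv:2409.02940.

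\bibitem[Me]{Me} A. Mellit, \emph{Homology of torus knots}, Geom. Topol. 26 (2022).

\bibitem[OY1]{OY1} A. Oblomkov, Z. Yun, \emph{Geometric representations of graded and rational Cherednik algebras}, Adv. Math. 292 (2016).

\bibitem[OY2]{OY2} A. Oblomkov, Z. Yun, \emph{The cohomology ring of certain compactified Jacobians}, arXiv:1710.05391.

\bibitem[OS]{OS} P. Ozsv\'ath, Z. Szab\'o, \emph{On knot Floer homology and lens space surgeries}, Topology 44 (2005).

\bibitem[Po]{Po} D. Popovi\'c, \emph{Khovanov--Rozansky homology over $\mathbb F[U,V]$}, arXiv:2608.29986.

\bibitem[Ra]{Ra} J. Rasmussen, \emph{Some differentials on Khovanov--Rozansky homology}, Geom. Topol. 19 (2015).

\bibitem[Sa1]{Sa1} M. Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. 24 (1988).

\bibitem[Sa2]{Sa2} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[Te]{Te} C. Teleman, \emph{The quantization conjecture revisited}, Ann. of Math. 152 (2000).

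\bibitem[Tr]{Tr} M.-T. Trinh, \emph{From the Hecke category to the unipotent locus}, arXiv:2106.07444.

\bibitem[WW]{WW} B. Webster, G. Williamson, \emph{A geometric model for Hochschild homology of Soergel bimodules}, Geom. Topol. 12 (2008).

\end{thebibliography}

\end{document}
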